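\documentclass[11pt,oneside,leqno]{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\renewcommand{\subsection}{\refstepcounter{subsection}%
\par\bigskip\noindent\textbf{\upshape\thesubsection. }}
\renewcommand{\subsubsection}{\refstepcounter{subsubsection}%
\par\medskip\noindent\textbf{\upshape\thesubsubsection. }}
\numberwithin{equation}{section}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\supp}{\operatorname{supp}}

\title{On unique continuation and oscillation of eigenfunctions
on the Sierpi\'nski carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the equation \(-\operatorname{div}(p\nabla u)+(q-\lambda\sigma)u=0\)
on the standard Sierpi\'nski carpet, where \(p\) is bounded and uniformly
positive, and \(q\), \(\sigma\) are finite signed measures. We prove that a
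nontrivial solution in a connected open set vanishes to finite order at every
point and has a zero set of measure zero. In particular, the Laplacian on the
carpet has no localized eigenfunctions. We deduce Courant's nodal domain
theorem and the equality of the index of inertia with the number of conjugate
points.
\end{abstract}
\maketitle

\section{Introduction}\label{par:intro}

\subsection\label{pt:setting}
Let \(K\subset[0,1]^2\) be the standard Sierpi\'nski carpet, generated by eight
homotheties \(\Psi_1,\dots,\Psi_8\) of ratio \(1/3\), and let \(\mathfrak m\) be
its normalized Hausdorff measure. Let \(p\) be a bounded, uniformly positive
Borel function on \(K\), let \(q\) and \(\sigma\) be finite signed Borel measures,
and let \(G\subseteq K\) be relatively open. We are concerned with the problem
\begin{equation}\label{eq:problem}
 -\operatorname{div}(p\nabla u)+(q-\lambda\sigma)u=0\ \text{ in }G,\qquad
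 u=0\ \text{ on }K\setminus G.
\end{equation}
All functions are real.

We give \eqref{eq:problem} a meaning through the canonical Dirichlet form
\((\mathcal E,\mathcal F)\) of the carpet. The following properties of this form
are known (see \cite{BB1}, \cite{BB2}, \cite{KZ}, \cite{BBKT}, \cite{Hi}).
\begin{itemize}
\item[(a)] It is a strongly local regular Dirichlet form in
\(L_2(K,\mathfrak m)\), with \(1\in\mathcal F\subset C(K)\) and
\((\max f-\min f)^2\leqslant C\,\mathcal E[f]\).
\item[(b)] It is invariant under the eight symmetries of the square.
\item[(c)] A continuous function \(f\) belongs to \(\mathcal F\) if and only if
all \(f\circ\Psi_i\) do. In that case
\(\mathcal E[f]=\varrho\sum_i\mathcal E[f\circ\Psi_i]\), with a constant
\(\varrho>1\).
\end{itemize}
We write \(\Gamma(f,g)\) for the energy measure, of total mass
\(\mathcal E(f,g)\). It depends locally on \(f\) and \(g\), obeys the Leibniz and
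chain rules, and vanishes on each level set of \(f\) (see \cite{FOT},
\cite{BH}). Put
\begin{gather*}
 \mathfrak t_\lambda(f,g)=\int p\,d\Gamma(f,g)+\int fg\,d(q-\lambda\sigma),\\
 \mathfrak H(G)=\{f\in\mathcal F\mid f=0\text{ on }K\setminus G\}.
\end{gather*}
An \emph{eigenfunction} of \eqref{eq:problem} is a nonzero
\(u\in\mathfrak H(G)\) such that \(\mathfrak t_\lambda(u,\cdot)=0\) on
\(\mathfrak H(G)\). Its \emph{nodal domains} are the components of
\(\{u\neq0\}\). For \(p=1\), \(q=0\), \(\sigma=\mathfrak m\), the choices \(G=K\)
and \(G=K\cap(0,1)^2\) give the Neumann and Dirichlet Laplacians.

\subsection
Our aim is to decide whether the equation in \eqref{eq:problem} has the unique
continuation property. On the Sierpi\'nski gasket, and on many other finitely
ramified fractals, it does not: there are \emph{localized} eigenfunctions, which
vanish on an open set \cite{FS}, \cite{BK}. For the carpet the question has, to
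our knowledge, been open even for harmonic functions and for eigenfunctions of
the Laplacian. For harmonic functions it asks whether the energy measure of a
nonconstant one has full support, a property relevant to the attainment problem
studied in \cite{KM}. Without unique continuation, the general theory \cite{KS}
allows an \(n\)-th eigenfunction \(n+k-1\) nodal domains, where \(k\) is the
multiplicity of the eigenvalue.

We show that unique continuation holds on the carpet. We prove a three-ball
inequality (\ref{prop:three}). We then show that a nontrivial solution cannot
vanish to infinite order at a point, or on a set of positive measure
(\ref{prop:strong}). Consequently there are no localized eigenfunctions
(\ref{prop:localized}), and Courant's bound \(n\) holds (\ref{prop:courant}).

\subsection
Our oscillation theorems follow the paper \cite{Vl} by Vladimirov on the Sturm--Liouville
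problem with singular coefficients. There the zeros of a solution are counted
through its quadratic form, restricted to functions cut off at a moving point.
No smoothness is needed. The one non-variational ingredient is the uniqueness
theorem for ordinary differential equations.

On the carpet that ingredient is missing, and we obtain it from a count of
sign changes. We cut a solution along its level sets and use the pieces as test
functions. This bounds the number of sign changes from both sides by the rate of
growth, and a comparison of the two bounds gives uniqueness. The scheme of
\cite{Vl} can then be carried through.

For measurable coefficients in the Euclidean plane, unique continuation and
Courant's theorem are proved by quasiconformal mappings (see \cite{Al}). That
method needs a two-dimensional gradient, whereas the martingale dimension of the
carpet is one \cite{Hi}. Several of the ideas we use instead have precedents.
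\begin{itemize}
\item The fast growth of solutions with many nodal domains goes back to Landis
\cite{La}.
\item For the relation between sign changes and growth in the Euclidean plane,
see \cite{NPS} and the work of Gelfond and Nadirashvili cited there.
\item Planarity and the maximum principle are used for a discrete unique
continuation problem in \cite{BCG}.
\item Folding and reflecting paths in the carpet is a device of \cite{BB1} and
\cite{BoK}.
\end{itemize}
Planarity is essential in our argument, and we claim nothing about carpets in
higher dimensions.

\subsection
An \emph{\(n\)-cell} is a set \(Q=\Psi_{i_1}\circ\dots\circ\Psi_{i_n}(K)\), and
its \emph{size} is \(|Q|=3^{-n}\). A cell is path-connected and contains the
boundary of its square. The \emph{holes} are the components of
\(\mathbb R^2\setminus K\), including the unbounded one. Their closures are
pairwise disjoint.

We use the geodesic distance \(d\) of \(K\). It satisfies
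\(|x-y|\leqslant d(x,y)\leqslant c_0\|x-y\|_\infty\) with an absolute constant
\(c_0\). Its open and closed balls \(B(x,r)\) and \(\overline B(x,r)\) are
path-connected. The word \emph{disc} always means an open Euclidean disc in the
plane.

The \emph{index of inertia} \(\ind(\mathfrak t_\lambda,G)\) is the largest
dimension of a subspace of \(\mathfrak H(G)\) on which \(\mathfrak t_\lambda\) is
negative definite. The letters \(c\), \(C\) denote positive constants that may
change from line to line. They depend only on the bounds for \(p\) and on an
upper bound for \(|q|(K)\).

\subsection
Section~\ref{par:aux} contains auxiliary facts on level sets of solutions and on
families of paths. Section~\ref{par:uc} proves unique continuation.
Section~\ref{par:osc} treats the oscillation properties of \eqref{eq:problem}.

Since \(q\) is arbitrary, in Sections~\ref{par:aux} and~\ref{par:uc} we take
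\(\lambda=0\) and write \(\mathfrak t=\mathfrak t_0\). A \emph{solution} in an
open set \(\Omega\subseteq K\) is a function \(u\) that locally coincides with
elements of \(\mathcal F\) and satisfies \(\mathfrak t(u,\varphi)=0\) for all
\emph{test functions}, that is, for all \(\varphi\in\mathcal F\) with compact
support in \(\Omega\).

\section{Level sets of solutions and bundles of paths}\label{par:aux}

\subsection
Define \(\alpha>0\) by \(3^{2\alpha}=\varrho\). By (a) and (c), the oscillation
of \(f\) on a cell \(Q\) is at most \(C|Q|^\alpha\mathcal E[f]^{1/2}\). Hence
\begin{equation}\label{eq:holder}
 |f(x)-f(y)|\leqslant C\,d(x,y)^\alpha\,\mathcal E[f]^{1/2}.
\end{equation}
For every ball \(B(y,\rho)\) with \(\rho\leqslant1\) there is a function
\(\psi\in\mathcal F\), compactly supported in it, such that
\begin{equation}\label{eq:cutoff}
 0\leqslant\psi\leqslant1,\qquad \psi=1\text{ on }B(y,\rho/2),\qquad
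 \mathcal E[\psi]\leqslant C\rho^{-2\alpha}.
\end{equation}
To see this, fix a nonnegative element of \(\mathcal F\) that equals \(1\) on
\(K\cap[0,1/2]^2\) and \(0\) on the upper and right sides. Its reflected copies
in the \(n\)-cells around a vertex of the grid \(3^{-n}\mathbb Z^2\) form a
function of energy at most \(C\varrho^n\). Take \(3^{-n}\) to be a small multiple
of \(\rho\), add up boundedly many such functions, and truncate at \(1\).

The next statement allows us to cut a solution along its zeros.

\subsubsection\label{prop:cut}
{\itshape Let \(u\) belong locally to \(\mathcal F\) in \(\Omega\), and let \(O\)
be a union of components of \(\{u\neq0\}\). Then \(u1_O\) belongs locally to
\(\mathcal F\), and \(\Gamma(u1_O,\varphi)=1_O\,\Gamma(u,\varphi)\). If \(u\) is a
solution and \(u>0\) on \(O\), then \(\mathfrak t(u1_O,\varphi)\leqslant0\) for
all test functions \(\varphi\geqslant0\).}

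\begin{proof}
Put \(u_\eta=\sign u\cdot(|u|-\eta)^+\). Near each point, \(u_\eta1_O\) coincides
either with \(u_\eta\) or with zero. For \(\eta'<\eta\), the energy measure of
\((u_\eta-u_{\eta'})1_O\) is the restriction of \(\Gamma(u,u)\) to
\(O\cap\{\eta'<|u|<\eta\}\). So \(u_\eta1_O\to u1_O\) as \(\eta\to0\), uniformly
and locally in energy. This gives the first two assertions.

For the last one, test the equation with
\(\varphi\cdot\min(u1_O/\eta,1)\). In the Leibniz rule, the term in which the
second factor is differentiated is nonnegative. Drop it and let \(\eta\to0\).
\end{proof}

\subsection
If \(f\in\mathcal F\) vanishes outside a ball \(B_0\) of small radius \(R_0\),
then \(\max f^2\leqslant CR_0^{2\alpha}\mathcal E[f]\) by \eqref{eq:holder}. So
for a suitable constant \(R_0<1/4\) we have
\(\mathfrak t[f]\geqslant c\,\mathcal E[f]\) on \(\mathfrak H(B_0)\). There is then
an \(f\in\mathfrak H(B_0)\) such that
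\(\mathfrak t(f,\varphi)=-\int\varphi\,dq\) for all
\(\varphi\in\mathfrak H(B_0)\), and taking \(\varphi=f\) gives
\(\max|f|\leqslant CR_0^{2\alpha}\). After decreasing \(R_0\), the function
\(h=1+f\) is a solution in \(B_0\) with \(1/2\leqslant h\leqslant2\).

If \(u\) is a solution in an open set \(\Omega\subseteq B_0\), we call \(w=u/h\) a
\emph{reduced solution} in \(\Omega\). Then \(-w\) is also a reduced solution.
The set \(\{w>t\}\) is the set where the solution \(u-th\) is positive.

\subsubsection\label{prop:max}
{\itshape Let \(w\) be a reduced solution in \(\Omega\) and \(t\in\mathbb R\).
Then each point of \(\{w>t\}\) is the origin of a path in \(\{w>t\}\) that leaves
any prescribed compact subset of \(\Omega\).}

\begin{proof}
The components of \(\{w>t\}\) are open and path-connected. Suppose that one of
them, \(O\), lies in a compact subset of \(\Omega\). By \ref{prop:cut},
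\(v=(u-th)1_O\) is a test function and
\(\mathfrak t[v]=\mathfrak t(u-th,v)=0\). Hence \(v=0\), which is impossible.
\end{proof}

\subsubsection\label{prop:growth}
{\itshape Let \(w\) be a reduced solution in
\(\Omega\supset\overline B(y,\rho)\), and let \(w(y)>t\). Let \(O\) be the
component of \(\{w>t\}\cap B(y,\rho)\) that contains \(y\). Then for every
\(e\in K\setminus O\)
\[
 w(y)-t\leqslant C\,\bigl(d(y,e)/\rho\bigr)^\alpha\,\sup_O\,(w-t).
\]}

\begin{proof}
We may assume \(d(y,e)<\rho/2\). Let \(v\) be the function \((u-th)1_O\) divided
by its supremum. Put \(f=(v+\psi-1)^+\), with \(\psi\) from \eqref{eq:cutoff}.
Then \(0\leqslant f\leqslant\psi\), and \ref{prop:cut} gives
\(\mathfrak t(v,f)\leqslant0\). Therefore
\[
 c\,\mathcal E[f]\leqslant\int p\,d\Gamma(v+\psi,f)\leqslant
 |q|(K)+C\,\mathcal E[\psi]^{1/2}\,\mathcal E[f]^{1/2},
\]
so that \(\mathcal E[f]\leqslant C\rho^{-2\alpha}\). Since \(f(y)=v(y)\) and
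\(f(e)=0\), it remains to apply \eqref{eq:holder}.
\end{proof}

From now on \(A\) is a fixed constant, with \(A^\alpha\geqslant8\), so large that
in the situation of \ref{prop:growth}
\begin{equation}\label{eq:eight}
 d(y,e)\leqslant\rho/A\quad\Longrightarrow\quad
 \sup_O\,(w-t)\geqslant8\,(w(y)-t).
\end{equation}

\subsection
We now measure how hard it is to run many separate paths through the carpet. A
\emph{bundle} is a finite nonempty family of paths in \(K\), repetitions allowed,
each joining the left side of the unit square to the right side. For \(m>0\), a
cell is \emph{\(m\)-crowded} if it meets more than the fraction \(1/m\) of these
paths. Put
\[
 F(m)=1+\min_{\text{bundles}}\#\{m\text{-crowded cells of all sizes}\}.
\]
The function \(F\) is nondecreasing and equals \(1\) for \(m\leqslant1\). Its
finiteness follows from \ref{prop:doubling} below. We shall not need its rate of
growth, because the same function appears in both of our bounds on the number of
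sign changes.

For a path \(\gamma\) of a bundle, let \(\hat\gamma\) be the union of its images
under the symmetries of the square. The planar set
\(\gamma^{(n)}=3^{-n}(\hat\gamma+\mathbb Z^2)\) is called the \emph{net} of
\(\gamma\). A path is \emph{\(n\)-long} if its projection on one of the axes has
length at least \(2\cdot3^{-n}\).

\subsubsection\label{prop:nets}
{\itshape Nets have the following properties.
\begin{itemize}
\item[\upshape(i)] If \(P\) is the union of all \(n\)-cells that meet a connected
set \(X\subseteq K\), then \(\gamma^{(n)}\cap P\) is path-connected and meets each
of these cells.
\item[\upshape(ii)] Every \(n\)-long path meets \(\gamma^{(n)}\).
\item[\upshape(iii)] If the bundle realizes \(F(m)\), then each \(n\)-cell
contains at most \(8F(m)\) cells that meet more than the fraction \(8/m\) of the
nets \(\gamma^{(n)}\).
\end{itemize}}

\begin{proof}
Every horizontal crossing of a square meets every vertical one, so
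\(\hat\gamma\) is path-connected. It meets all four sides. By symmetry, the
intersection of \(\gamma^{(n)}\) with a closed grid square is exactly one copy of
\(\hat\gamma\), and the copies in two squares with a common side intersect.

If two \(n\)-cells share only a vertex, then a third \(n\)-cell contains that
vertex, because the closures of the holes are disjoint. So the \(n\)-cells
containing a given point are linked through common sides. Since \(X\) is
connected, the same holds for all the cells of \(P\). This proves (i).

An \(n\)-long path crosses a row or a column of the grid, and the net contains
paths running arbitrarily far along that row or column. This proves (ii).

For (iii), rescale the \(n\)-cell to \(K\). If a cell meets more than the fraction
\(8/m\) of the sets \(\hat\gamma\), then one of its eight symmetric images is
\(m\)-crowded.
\end{proof}

\subsubsection\label{prop:doubling}
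{\itshape For all \(m>0\) we have \(F(2m)\leqslant CF(m)\).}

\begin{proof}
There are \(32\) horizontal rows consisting entirely of \(5\)-cells. They are
pairwise disjoint, and a cell of size at most \(3^{-5}\) meets at most two of
them. Take a bundle realizing \(F(m)\). For each of its paths \(\gamma\) and each
of the rows, choose a path in \(\gamma^{(5)}\) that runs inside that row from the
left side to the right side.

By \ref{prop:nets}\,(iii), all but \(8^6F(m)\) of the cells of size at most
\(3^{-5}\) meet at most the fraction \((2/32)(8/m)=1/(2m)\) of the new paths.
There are fewer than \(8^5\) larger cells.
\end{proof}

\subsubsection\label{prop:fold}
{\itshape Suppose that \(\nu\geqslant1\) paths, all \(n\)-long, lie in the union
of at most \(100\) \(n\)-cells. Let \(S\) be the number of cells, contained in
these \(n\)-cells, that meet at least two of the paths. Then
\(F(\nu)\leqslant C(1+S)\).}

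\begin{proof}
Apply the map \(s\mapsto\operatorname{dist}(3^ns,2\mathbb Z)\) to each
coordinate. The resulting map of the plane is continuous and sends each
\(n\)-cell onto \(K\) by a similarity. The image of each path contains a
left-to-right crossing, after interchanging the coordinates if necessary. We
obtain a bundle of \(\nu\) paths.

Under the two maps used, a cell has at most \(200\) preimage cells in the given
\(n\)-cells. If it meets more than \(200\) paths of the bundle, then one of these
preimages meets two of the original paths. Hence \(F(\nu/200)\leqslant1+2S\), and
we apply \ref{prop:doubling}.
\end{proof}

\section{Sign changes and unique continuation}\label{par:uc}

\subsection
We first show that many nodal domains force fast growth.

\subsubsection\label{prop:upper}
{\itshape Let \(w\) be a reduced solution in \(\Omega\supset\overline B(x,R)\),
with \(|w|\leqslant M\) on \(B(x,R)\), and let \(R/r\) exceed a sufficiently
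large constant. Suppose that \(\nu\geqslant2\) different components of
\(\{w\neq0\}\cap B(x,R)\) contain points of \(B(x,r)\) at which
\(|w|\geqslant\varepsilon>0\). Then
\[
 \frac{F(\nu)}{\nu}\leqslant C+C\,\frac{\log(M/\varepsilon)}{\log(R/r)}.
\]}

\begin{proof}
Put \(R'=R/(8A)\) and \(\ell=1+\log(M/\varepsilon)\). We may assume \(r<R'\). Let
\(\rho(y)\) be the distance from \(y\) to the zeros of \(w\) in
\(\overline B(x,R)\). The connected set \(B(x,r)\) contains a zero, so
\(\rho\leqslant2R'\) on \(B(x,R')\) and \(\rho\leqslant R\) on \(B(x,R/2)\). By
\ref{prop:growth},
\begin{equation}\label{eq:decay}
 |w(y)|\leqslant CM\,(\rho(y)/R)^\alpha\qquad\text{for }y\in B(x,R/2).
\end{equation}

\emph{Step 1: a path in each component.} Let \(y_0\) be one of the given points,
say with \(w(y_0)\geqslant\varepsilon\). Suppose that \(y_i\in B(x,R')\) with
\(w(y_i)>0\) has been constructed, and put \(\rho_i=\rho(y_i)\). Apply
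\eqref{eq:eight} with \(t=w(y_i)/2\) in the ball
\(B(y_i,A\rho_i)\subset B(x,R/2)\). We get a path in this ball that starts at
\(y_i\), stays in \(\{w>w(y_i)/2\}\), and ends where \(w\geqslant4w(y_i)\).
Follow it until \(\rho\) first equals \(\rho_i/(A+1)\), or to its end if this
never happens. Call the part traversed the \(i\)-th piece, and its endpoint
\(y_{i+1}\). On the \(i\)-th piece
\[
 \rho_i/(A+1)\leqslant\rho\leqslant(A+1)\rho_i.
\]

Define \(\theta\) by \((A+1)^\theta=3\), so that \(\theta<\alpha\). In passing from
\(y_i\) to \(y_{i+1}\), the quantity \(w\rho^{-\theta}\) is multiplied by at least
\(3/2\) in the first case and by at least \(4/3\) in the second. It starts from
at least \(\varepsilon R^{-\theta}\), and by \eqref{eq:decay} it never exceeds
\(CMR^{-\theta}\). So after \(J\leqslant C\ell\) steps we reach a point
\(y_J\notin B(x,R')\), where we stop. By \eqref{eq:decay} we also have
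\(\log(R/\rho_0)\leqslant C\ell\).

\emph{Step 2: counting cells.} We claim that this path meets at most \(C\ell\)
cells of size at most \(R/(2c_0)\) that contain a zero of \(w\). Such cells lie in
\(B(x,R)\). If one of them has size \(s\) and meets the \(i\)-th piece, then
\(\rho_i\leqslant C_1s\), where \(C_1=c_0(A+1)\).

For fixed \(s\), split the indices with \(\rho_i\leqslant C_1s\) into maximal runs
of consecutive indices. The pieces of one run lie within distance \(AC_1s\) of a
curve of length at most \(A\sum\rho_i\), the sum being over the run. Hence they
meet at most \(C(1+\sum\rho_i/s)\) cells of size \(s\).

Now sum over all runs and all sizes \(s=3^{-n}\leqslant R/(2c_0)\). For each \(i\)
the terms \(\rho_i/s\) form a geometric progression with sum at most \(C\). An
index \(i\geqslant1\) begins a run only if
\(\rho_i\leqslant C_1s<\rho_{i-1}\leqslant(A+1)\rho_i\), which happens for at most
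\(C\) sizes. The index \(0\) begins a run for at most \(C\ell\) sizes. This proves
the claim.

\emph{Step 3: folding.} We have \(\nu\) paths, lying in different components. A
cell of size at most \(R/(2c_0)\) that meets two of them is connected, so it
contains a zero. By Step~2 there are at most \(C\nu\ell\) such cells.

Let \(n\) be even, with \(r\leqslant3^{-n}\leqslant R'/(4c_0)\). Each path has an
\(n\)-long subpath in the annulus
\(2\cdot3^{-n}\leqslant\|y-x\|_\infty\leqslant4\cdot3^{-n}\). At most \(100\)
\(n\)-cells meet this annulus, and they lie in the set
\(3^{-n}\leqslant\|y-x\|_\infty\leqslant5\cdot3^{-n}\). These sets are disjoint
for different even \(n\), and there are \(L\geqslant c\log(R/r)\) admissible
values of \(n\). Summing \ref{prop:fold} over them gives
\(LF(\nu)\leqslant CL+C\nu\ell\).
\end{proof}

\subsection
In the opposite direction, fast growth forces many nodal domains.

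\subsubsection\label{prop:lower}
{\itshape Let \(w\) be a reduced solution in \(\Omega\), and let \(\mathbb D\) be a
disc with \(\overline B(x,6r)\subset\mathbb D\) and
\(K\cap\overline{\mathbb D}\subset\Omega\). Let \(\varepsilon>0\) and
\(|w|\leqslant\varepsilon\) on \(B(x,r)\). Suppose that at most \(\nu\) components
of \(\{w\neq0\}\cap\mathbb D\), where \(\nu\geqslant1\), contain points of
\(B(x,6r)\) at which \(|w|\geqslant\varepsilon\). Then
\[
 \sup_{B(x,3r)}|w|\leqslant\varepsilon\,\exp\bigl(C+CF(\nu)/\nu\bigr).
\]}

\begin{proof}
Suppose that \(|w|>4^{N+1}\varepsilon\) at a point of \(B(x,3r)\), for an integer
\(N\geqslant1\). We must show that \(N\leqslant CF(\nu)/\nu\).

Put \(a=3c_0A\) and \(H=20a\), and let \(n\) be the least integer with
\(H3^{-n}\leqslant r\). By \ref{prop:max} there is a path
\(\beta\subset\overline B(x,4r)\), of diameter at least \(r\), on which
\(|w|>4^{N+1}\varepsilon\). It is \(n\)-long. Let \(m\) be a number to be chosen at
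the end, and consider the nets \(\gamma^{(n)}\) of a bundle realizing \(F(m)\).

\emph{Step 1: a covering adapted to the nets.} We consider only the \(n\)-cells
that meet \(\overline B(x,5r)\), of which there are at most \(C\), and the cells
contained in them. Call such a cell \(Q\)
\begin{itemize}
\item \emph{heavy}, if it meets more than the fraction \(8/m\) of the nets;
\item \emph{split}, if its distance from some heavy cell of the same size is at
most \(H|Q|\);
\item a \emph{leaf}, if it is maximal among the cells that are not split.
\end{itemize}
Both heaviness and splitness pass from a cell to its parent. By
\ref{prop:nets}\,(iii) there are at most \(CF(m)\) heavy cells. Hence there are at
most \(CF(m)\) split cells and leaves. The leaves cover \(\overline B(x,5r)\), and
none of them is heavy.

Call two leaves \(Q\), \(Q'\) \emph{neighbours} if
\(d(Q,Q')\leqslant\frac H2\max(|Q|,|Q'|)\). The sizes of neighbours differ by a
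factor of at most \(3\). Indeed, let \(|Q'|\leqslant|Q|/9\). The parent of \(Q'\)
is split, so it lies within distance \(H|Q|/3\) of a heavy cell smaller than
\(Q\). The ancestor of that cell of size \(|Q|\) is heavy, so its distance from
\(Q\) exceeds \(H|Q|\). Thus \(d(Q,Q')>(H-H/3-c_0/3)|Q|\geqslant H|Q|/2\). It
follows that each leaf has at most \(C\) neighbours.

\emph{Step 2: the choice of a level.} Put
\[
 E_j=\{y\in\overline B(x,6r)\mid|w(y)|\geqslant4^j\varepsilon\}.
\]
A given leaf can meet \(E_j\) and miss \(E_{j+1}\) for at most one \(j\). Fix
\(j\in\{1,\dots,N\}\) for which at most \(CF(m)/N\) leaves do so, and call those
leaves \emph{exceptional}.

Call a leaf \(Q\) \emph{near} if \(d(Q,E_j)\leqslant3a|Q|\). Let \(U\) be an
\(n\)-cell containing \(x\). Since \(E_j\) misses \(B(x,r)\), no near leaf meets
\(U\). On the other hand, the near leaves cover \(\beta\).

By \ref{prop:nets}\,(i) and (ii), each net contains a path from \(U\) to \(\beta\)
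inside the \(n\)-cells that meet \(\overline B(x,4r)\). Stop this path at its first
point in a near leaf. Call the result an \emph{access path}, and that leaf its
\emph{terminal leaf}. Every point of an access path lies in some leaf that is not
near. For the endpoint this holds because the leaves are closed and finite in
number.

No leaf is heavy, so there are at least \(m/8\) different terminal leaves. Discard
those that are exceptional or have an exceptional neighbour. From the rest choose
a maximal family \(Q_1,\dots,Q_k\) in which no two are neighbours. Then
\begin{equation}\label{eq:k}
 k\geqslant c_1m-CF(m)/N,
\end{equation}
with a constant \(c_1>0\). For each \(Q_i\) keep one access path, with endpoint
\(z_i\in Q_i\). We shall prove that \(k\leqslant4\nu\), and for this we may assume
\(k\geqslant1\).

\emph{Step 3: both signs can be reached near each \(Q_i\).} Let \(y_i\) be a point
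of \(E_j\) nearest to \(z_i\). Fix a geodesic \([z_i,y_i]\), and put
\(Y_i=B(y_i,a|Q_i|)\). Since \(d(z_i,y_i)\leqslant4a|Q_i|\), the set
\([z_i,y_i]\cup\overline{Y_i}\) lies within distance \(H|Q_i|/4\) of \(z_i\). These
sets are therefore pairwise disjoint and contained in \(B(x,5r)\).

Every leaf that meets \(\overline{Y_i}\) is a neighbour of \(Q_i\). Its size is at
least \(|Q_i|/3\), so it is near. Hence \(\overline{Y_i}\) misses \(U\) and all
access paths.

Put \(t=2\cdot4^j\varepsilon\). Then \(|w|\leqslant t/2\) on \(U\), on the access
paths and on the geodesics \([z_i,y_i]\). A leaf containing \(y_i\) is not
exceptional and has size at most \(3|Q_i|\). So there is a point \(e_i\) with
\[
 |w(e_i)|\geqslant2t,\qquad d(y_i,e_i)\leqslant3c_0|Q_i|=a|Q_i|/A.
\]
Let \(O\) be the component of \(\{w>-t\}\cap Y_i\) that contains \(y_i\). If
\(w\leqslant t\) on \(O\), then \(e_i\notin O\), and \eqref{eq:eight} gives the
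false inequality \(2t\geqslant8\cdot t/2\). So there is a path
\(\pi_i^+\subset Y_i\cap\{w>-t\}\) from \(y_i\) to a point \(x_i^+\) with
\(w(x_i^+)>t\). In the same way there is a path
\(\pi_i^-\subset Y_i\cap\{w<t\}\) from \(y_i\) to a point \(x_i^-\) with
\(w(x_i^-)<-t\).

\emph{Step 4: counting sign changes.} By \ref{prop:max}, there is a path
\(\beta_i^\pm\) in \(\{\pm w>t\}\) from \(x_i^\pm\) to the circle
\(\partial\mathbb D\). We stop it when it first reaches the circle. In their
cyclic order, the endpoints of these paths fall into \(2s\) groups of alternating
sign. Cover the groups by \(2s\) disjoint closed arcs. The union of these arcs and
of all paths \(\beta_i^\pm\) has at most \(2s\) components, and each component
contains paths of one sign only. Call these components \emph{poles}.

Let \(T\) be the union of \(U\), the \(k\) access paths and the segments
\([z_i,y_i]\setminus Y_i\). It is compact and path-connected, and it misses the
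poles and all the balls \(Y_i\). Three paths leave \(y_i\) inside
\(\overline{Y_i}\):
\begin{itemize}
\item the geodesic towards \(z_i\), which reaches \(T\) and meets no pole;
\item \(\pi_i^+\), which misses \(T\) and the negative poles, and which we stop
at the first positive pole;
\item \(\pi_i^-\), which misses \(T\) and the positive poles, and which we stop
at the first negative pole.
\end{itemize}
Replace \(T\), the poles and these \(k\) triples of paths by finite trees
contained in them that join the points of contact. After contraction we obtain a
simple planar bipartite graph with \(3k\) edges and at most \(k+2s+1\) vertices.
Euler's formula gives \(3k\leqslant2(k+2s+1)-4\), so \(k\leqslant4s\).

Choose one path \(\beta_i^\pm\) from each group. Put two of the \(2s\) endpoints
in the same class if their paths start in the same component of
\(\{w\neq0\}\cap\mathbb D\). There are at most \(\nu\) classes. By the Jordan curve
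theorem, different classes do not interlace on the circle. Hence some class
consists of cyclically consecutive points. As the signs alternate, it is a single
point. Remove this point together with an adjacent one, and repeat. By induction
there are at least \(s\) classes. Thus \(k\leqslant4s\leqslant4\nu\).

Finally take \(m=8\nu/c_1\) in \eqref{eq:k}. We get \(4\nu\leqslant CF(m)/N\), and
\(F(m)\leqslant CF(\nu)\) by \ref{prop:doubling}.
\end{proof}

\subsection
We now compare the two bounds. For a solution \(u\) write
\(M(x,r)=\sup_{B(x,r)}|u|\).

\subsubsection\label{prop:three}
{\itshape There is a constant \(C_*\) with the following property. Let \(u\) be a
solution in \(\Omega\supset\overline B(x,R)\), let \(0<r<R<R_0\), and suppose that
\(\vartheta=C_*/\log(R/r)\leqslant1/2\). Then
\[
 M(x,3r)\leqslant C\,M(x,r)^{1-\vartheta}\,M(x,R)^{\vartheta}.
\]}

\begin{proof}
Shrink \(\Omega\) so that it lies in \(B(x,R_0)\). Since
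\(1/2\leqslant h\leqslant2\), it is enough to prove the inequality for the reduced
solution \(w\), and in this proof \(M\) refers to \(w\). We may assume
\(M(x,R)>0\). Take \(\varepsilon>0\) with
\(M(x,r)\leqslant\varepsilon\leqslant M(x,R)\).

Let \(\mathbb D\) be the disc with centre \(x\) and radius \(R/c_0\). Then
\(B(x,R/c_0)\subset\mathbb D\) and
\(K\cap\overline{\mathbb D}\subset\overline B(x,R)\). Let \(\nu\) be the number of
components of \(\{w\neq0\}\cap\mathbb D\) that contain points of \(B(x,6r)\) with
\(|w|\geqslant\varepsilon\). It is finite by compactness.

If \(\nu\leqslant1\), then \ref{prop:lower} gives
\(M(x,3r)\leqslant C\varepsilon\). Otherwise apply \ref{prop:upper} with the radii
\(6r\) and \(R/c_0\), and insert the result in \ref{prop:lower}. If \(C_*\) is
large enough, then in both cases
\(M(x,3r)\leqslant C\varepsilon\,(M(x,R)/\varepsilon)^\vartheta\). Let
\(\varepsilon\) tend to \(M(x,r)\).
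\end{proof}

\subsubsection\label{prop:weak}
{\itshape A solution in a connected open set \(\Omega\) that vanishes on a
nonempty open subset vanishes identically.}

\begin{proof}
Suppose that \(u=0\) near \(x\), and that \(\overline B(x,R)\subset\Omega\) with
\(R<R_0\). Repeated use of \ref{prop:three} shows that \(u=0\) on
\(B(x,e^{-2C_*}R)\). So the interior of the zero set is closed in \(\Omega\).
\end{proof}

\subsection
To bound the order of vanishing, we need to know that nodal domains do not
accumulate.

\subsubsection\label{prop:finite}
{\itshape Let \(u\) be a solution in \(\Omega\), let \(X\subset\Omega\) be compact,
and let \(\eta>0\). Then only finitely many components of \(\{u\neq0\}\) contain a
path that lies in \(X\) and has diameter at least \(\eta\).}

\begin{proof}
Suppose that there are such paths \(\gamma_n\) in different components \(D_n\),
\(n\geqslant0\). We may assume that they converge, in the Hausdorff metric, to a
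nondegenerate continuum \(Z\subset X\).

\emph{Case 1: some \(z\in Z\) lies on the boundary of no hole.} In this case we use
only that the paths approach \(z\) and have diameters bounded from below.

All triadic squares that contain \(z\) are squares of cells. So there are
arbitrarily small rectangular loops \(\zeta\subset K\) around \(z\). Choose one,
and a small open round annulus centred at \(z\) that contains \(\zeta\) and meets
\(K\) only inside \(\Omega\). Dropping finitely many paths and shortening the
others, we may assume that each \(\gamma_n\) is an arc crossing the annulus.

Let \(W\) be the annulus cut along \(\gamma_0\). The other arcs are linearly
ordered between the two banks of the cut. After passing to a subsequence and
naming the banks suitably, they move monotonically from the left bank towards the
right one. Let \(W_n\) be the open part of \(W\) to the left of \(\gamma_n\), and
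put \(W_\infty=\bigcup W_n\). A component of \(W\cap\{u\neq0\}\) meets at most one
of the arcs. Hence \(O=W_\infty\cap\{u\neq0\}\) is a union of such components.

We claim that \(u1_O\) is a solution in \(W\cap K\). For a test function
\(\varphi\geqslant0\) in \(W\cap K\), consider the finite signed measure
\[
 \mu_\varphi=p\,\Gamma(u,\varphi)+u\varphi\,q.
\]
It is carried by \(\supp\varphi\cap\{u\neq0\}\), and
\(\mathfrak t(u1_O,\varphi)=\mu_\varphi(W_\infty)\) by \ref{prop:cut}. Since
\(\gamma_n\subset D_n\), the sets \((\supp\varphi\cap W_n)\setminus D_n\) and
\(\supp\varphi\setminus(W_n\cup D_n)\) are compact and disjoint. Choose
\(\chi\in\mathcal F\) with \(0\leqslant\chi\leqslant1\), equal to \(1\) near the
first set and to \(0\) near the second. Then
\[
 0=\mathfrak t(u,\chi\varphi)
  =\mu_\varphi(W_n\setminus D_n)+\mu_{\chi\varphi}(D_n).
\]
By \ref{prop:cut}, the numbers \(\mu_{\chi\varphi}(D_n)\) and
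\(\mu_{(1-\chi)\varphi}(D_n)\) are both nonpositive or both nonnegative. Therefore
\(|\mu_\varphi(W_n\setminus D_n)|\leqslant|\mu_\varphi(D_n)|\). The sets \(D_n\)
are disjoint, so \(|\mu_\varphi|(D_n)\to0\), and hence
\(\mu_\varphi(W_\infty)=0\). Every test function is a difference of nonnegative
ones, so the claim follows.

The loop \(\zeta\) contains an open arc that runs in \(W\cap K\) from the left bank
to the right bank. Short end pieces of this arc lie in \(D_0\), so they miss all
\(\gamma_n\) with \(n\geqslant1\). The left piece lies in \(O\). The right piece
lies in a component of \(W\cap\{u\neq0\}\) disjoint from \(O\). Thus, in one
component of \(W\cap K\), the solution \(u1_O\) is nonzero and vanishes on an open
set. This contradicts \ref{prop:weak}.

\emph{Case 2: \(Z\) is covered by the boundaries of the holes.} By Sierpi\'nski's
theorem \cite[Theorem~6.1.27]{En}, a continuum covered by countably many pairwise
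disjoint closed sets lies in one of them. So \(Z\) contains a segment of the
boundary of a hole. Choose on it a point \(z\) that is not a vertex of any triadic
grid. A small cell \(Q\subset\Omega\) containing \(z\) is then a neighbourhood of
\(z\) in \(K\), and \(z\) is an interior point of one of its sides.

Reflect \(Q\) in that side. Extend \(u\) and \(p\) evenly, and add to \(q|_Q\) its
mirror image. Map the two cells by a similarity onto two \(1\)-cells with a common
side. By (b) and (c), after the measure is multiplied by a constant, we obtain a
solution of an equation of the same kind near the image of \(z\). This point lies
on the boundary of no hole. Folding back along the common side maps connected sets
to connected sets, so the parts of the paths \(\gamma_n\) near \(z\) still lie in
different components. We are in Case~1.
\end{proof}

The results of this section are summed up as follows.

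\subsubsection\label{prop:strong}
{\itshape Let \(u\not\equiv0\) be a solution in a connected open set \(\Omega\).
For every compact \(X\subset\Omega\) there are \(C_u,r_u>0\) such that
\[
 0<M(x,3r)\leqslant C_u\,M(x,r)\qquad\text{for }x\in X,\ 0<r\leqslant r_u.
\]
In particular, \(u\) does not vanish to infinite order at any point of
\(\Omega\). Moreover, \(\mathfrak m(\{u=0\})=0\).}

\begin{proof}
The positivity of \(M\) follows from \ref{prop:weak}. By compactness it is enough
to prove the other inequality for \(x\in K\cap\frac12\mathbb D\). Here
\(\mathbb D\) is a small disc centred at a point of \(X\), and its multiples are
concentric with it.

By \ref{prop:max}, each component of \(\{u\neq0\}\cap\mathbb D\) that meets
\(\frac23\mathbb D\) contains a path from \(\frac23\mathbb D\) to the boundary of
\(\frac34\mathbb D\). By \ref{prop:finite}, applied in \(K\cap\mathbb D\), there
are finitely many such components. For small \(r\) we have
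\(\overline B(x,6r)\subset\frac23\mathbb D\). So \ref{prop:lower} applies, with
\(\varepsilon=\sup_{B(x,r)}|w|\) and with \(\nu\) independent of \(x\) and \(r\).
This proves the inequality. Iterating it bounds \(M(x,r)\) from below by a power
of \(r\).

Now take \(y\in B(x,r)\) with \(|u(y)|\geqslant M(x,r)/2\). Apply
\ref{prop:growth} to \(\pm w\) in \(B(y,r)\), with \(t=0\). Together with the
inequality just proved, it shows that \(u\) has no zeros in \(B(y,c_ur)\), where
\(c_u\in(0,1)\) does not depend on \(r\). Since
\(\mathfrak m(B(x,r))\asymp r^{\log8/\log3}\), the zero set has no points of
density. Hence it has measure zero.
\end{proof}

\section{Oscillation theorems}\label{par:osc}

\subsection
We return to problem \eqref{eq:problem}, and apply the preceding results with
\(q-\lambda\sigma\) in place of \(q\).

\subsubsection\label{prop:localized}
{\itshape Let \(G\) be connected. Then no eigenfunction of \eqref{eq:problem}
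vanishes on a subset of \(G\) of positive measure. In particular, the Neumann and
Dirichlet Laplacians on the carpet have no localized eigenfunctions. The energy
measure of a nonconstant harmonic function in \(G\) charges every nonempty open
subset of \(G\).}

\begin{proof}
The assertions on eigenfunctions are contained in \ref{prop:strong}. Suppose that
the energy measure of a harmonic function vanishes on an open set. By (a) and (c)
the function is constant on every cell in that set. Subtract the constant for one
such cell and apply \ref{prop:weak}.
\end{proof}

\subsection
The remaining arguments follow the variational scheme of \cite{Vl}, with
\ref{prop:weak} in place of the uniqueness theorem for ordinary differential
equations. Give \(\mathcal F\) the scalar product
\(\int p\,d\Gamma(f,g)+\int fg\,d\mathfrak m\). By \eqref{eq:holder}, the embedding
of \(\mathcal F\) in \(C(K)\) is compact. Hence \(\mathfrak t_\lambda\) is the form
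of an operator \(1+V_\lambda\), where \(V_\lambda\) is compact and self-adjoint. In
particular, all indices of inertia are finite.

\subsubsection\label{prop:strict}
{\itshape Let \(\mathfrak t_\lambda\) be nonpositive on a subspace
\(\mathfrak M\subset\mathfrak H(G)\). Suppose that all elements of \(\mathfrak M\)
vanish on an open set that meets every component of \(G\). Then
\(\dim\mathfrak M\leqslant\ind(\mathfrak t_\lambda,G)\).}

\begin{proof}
Otherwise some nonzero \(f\in\mathfrak M\) is orthogonal to the negative spectral
subspace of the form on \(\mathfrak H(G)\). As
\(\mathfrak t_\lambda[f]\leqslant0\), the function \(f\) lies in the kernel of this
form, so it is a solution in \(G\). By \ref{prop:weak} it is zero, a
contradiction.
\end{proof}

For \(0\leqslant\tau\leqslant2\) put
\(K_\tau=\{(y_1,y_2)\in K\mid y_1+y_2<\tau\}\). Call \(\tau\) a \emph{conjugate
point} if the form \(\mathfrak t_\lambda\) on \(\mathfrak H(K_\tau)\) has a
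nontrivial kernel. The dimension of this kernel is the \emph{multiplicity} of
\(\tau\).

\subsubsection\label{prop:conjugate}
{\itshape For \(\lambda\in\mathbb R\) and \(0<b\leqslant2\), the number of
conjugate points in \((0,b)\), counted with multiplicity, equals
\(\ind(\mathfrak t_\lambda,K_b)\).}

\begin{proof}
Let \(\Pi_\tau\) be the orthogonal projection of \(\mathcal F\) onto
\(\mathfrak H(K_\tau)\). These projections increase with \(\tau\), and \(\Pi_0=0\).
They are strongly continuous from the left, because each
\(f\in\mathfrak H(K_\tau)\) is the limit of the functions
\(\sign f\cdot(|f|-\eta)^+\), which have compact support in \(K_\tau\).

They are also strongly continuous from the right. Indeed, a point of local maximum
of \(y_1+y_2\) on \(K\) must be the upper right corner of every small cell that
contains it, and only \((1,1)\) has this property. So for \(\tau<2\), a continuous
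function that vanishes where \(y_1+y_2>\tau\) also vanishes where
\(y_1+y_2=\tau\).

Since \(V_\lambda\) is compact, the operator \(1+\Pi_\tau V_\lambda\Pi_\tau\) is
norm continuous in \(\tau\). Its min-max values \(\Lambda_n(\tau)\) are therefore
continuous. They do not increase, and \(\Lambda_n(0)=1\). The number of negative
ones is \(\ind(\mathfrak t_\lambda,K_\tau)\), and the number of vanishing ones is
the multiplicity of \(\tau\).

It remains to show that each \(\Lambda_n\) has at most one zero. Suppose that
\(\Lambda_n(\tau)=\Lambda_n(\tau')=0\) with \(\tau<\tau'\). Then
\(\mathfrak t_\lambda\) is nonpositive on an \(n\)-dimensional subspace of
\(\mathfrak H(K_\tau)\), while \(\ind(\mathfrak t_\lambda,K_{\tau'})<n\). Every
component of \(K_{\tau'}\) has a boundary point with \(y_1+y_2=\tau'\), so it meets
the open set \(\{y_1+y_2>\tau\}\). This contradicts \ref{prop:strict}.
\end{proof}

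\subsection
We finish with the count of nodal domains. The weight \(\sigma\) may change sign.

\subsubsection\label{prop:courant}
{\itshape Let \(G\) be connected. An eigenfunction of \eqref{eq:problem} with
eigenvalue \(\lambda\in\mathbb R\) has at most \(\ind(\mathfrak t_\lambda,G)+1\)
nodal domains. Suppose also that \(\mathfrak t_\xi\) is positive on
\(\mathfrak H(G)\) for some \(\xi\in\mathbb R\), and number the eigenvalues with
multiplicity as
\[
 \ldots\leqslant\lambda_{-2}\leqslant\lambda_{-1}<\xi<\lambda_1\leqslant
 \lambda_2\leqslant\ldots,
\]
where either sequence may be finite or empty. Then every eigenfunction with
eigenvalue \(\lambda_n\) has at most \(|n|\) nodal domains.}

\begin{proof}
Let \(D_0,\dots,D_k\) be different nodal domains of \(u\). By \ref{prop:cut}, the
functions \(u_i=u1_{D_i}\) belong to \(\mathfrak H(G)\). They satisfy
\(\mathfrak t_\lambda(u_i,u_j)=0\) for \(i\neq j\), and
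\(\mathfrak t_\lambda[u_i]=\mathfrak t_\lambda(u,u_i)=0\). All elements of the span
of \(u_1,\dots,u_k\) vanish on \(D_0\). So \ref{prop:strict} gives
\(k\leqslant\ind(\mathfrak t_\lambda,G)\).

If \(\mathfrak t_\xi\) is positive, it is an equivalent scalar product on
\(\mathfrak H(G)\). With respect to it, \(\mathfrak t_\lambda\) is the form of
\(1-(\lambda-\xi)S\), where \(S\) is compact and self-adjoint, with nonzero
eigenvalues \((\lambda_n-\xi)^{-1}\). Hence \(\ind(\mathfrak t_\lambda,G)\) is the
number of eigenvalues lying strictly between \(\xi\) and \(\lambda\). For
\(\lambda=\lambda_n\) this number is at most \(|n|-1\).
\end{proof}

For \(p=1\), \(q=0\) and \(\sigma=\mathfrak m\), any \(\xi<0\) is admissible. Thus
\ref{prop:courant} contains Courant's theorem for the Neumann and Dirichlet
Laplacians on the carpet.

\end{document}
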